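\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{rema}{Remark}
\newtheorem{Defi}{Definition}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}

\begin{document}
\title{Hilbert's tenth problem for bounded analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

This paper deals with polynomial equations whose unknowns are bounded
analytic functions of one complex variable. Let $D$ be the open unit
disc, with coordinate $z$, and let $\mathcal{O}(D)$ be its ring of
holomorphic functions. The subrings we have in mind are
$$\mathcal{O}(\overline{D})\subset A(D)\subset H^\infty(D).$$
They consist respectively of the functions holomorphic near the closed
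disc, of those which extend continuously to it, and of the bounded ones.

\begin{Defi}
Let $R$ be a commutative $\mathbb{Z}[z]$-algebra. Hilbert's tenth
problem for $R$ is undecidable if no algorithm decides whether a finite
system of polynomial equations with coefficients in $\mathbb{Z}[z]$ has
a solution in $R$. A subset of $R^k$ is Diophantine if it is a coordinate
projection of the solution set of a finite system of polynomial
equations with coefficients in $R$.
\end{Defi}

Write $R_0$ for the ring of those elements of $\mathbb{Q}(z)$ which have
no pole in $\overline{D}$. The main theorem treats at once all the rings
lying between $R_0$ and $\mathcal{O}(D)$:

\begin{theo}\label{main}
There is an algorithm which associates to each
$P\in\mathbb{Z}[X_1,\ldots,X_m]$ a finite system $\Sigma_P$ of polynomial
equations with coefficients in $\mathbb{Z}[z]$, such that the following
are equivalent:

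i) $P$ has a zero in $\mathbb{Z}^m$;

ii) $\Sigma_P$ has a solution in $R_0$;

iii) $\Sigma_P$ has a solution in $\mathcal{O}(D)$.
\end{theo}

By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{mat},
no algorithm decides i). We thus obtain:

\begin{coro}\label{coroh10}
Hilbert's tenth problem is undecidable for $H^\infty(D)$, for the disc
algebra $A(D)$, and for $\mathcal{O}(\overline{D})$.
\end{coro}

\begin{rema}
It is essential to allow $z$ in the coefficients. A system over
$\mathbb{Z}$ is solvable in one of these rings exactly when it is
solvable in $\mathbb{C}$. On the other hand, one equation is enough,
since $x^2-zy^2=0$ forces $x=y=0$ in $\mathcal{O}(D)$.
\end{rema}

Decision problems for rings of analytic functions go back to
R.~M.~Robinson \cite{robinson}, who showed that the full first order
theory of entire functions is undecidable. The corresponding result for
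the disc is due to Denef and Gromov. The question for equations is
discussed by Rubel \cite{rubel} and in the survey of Pheidas and Zahidi
\cite{pz}. It has a negative answer for polynomials \cite{denef}, for
$p$-adic entire functions \cite{lp} and for exponential polynomials
\cite{cgppv}. We know of no earlier answer for the three rings of
corollary \ref{coroh10}.

The proofs in \cite{denef}, \cite{lp}, \cite{cgppv} show that
$\mathbb{Z}$ is a Diophantine subset of the ring. For bounded functions
this is false, and no other Diophantine set can serve as a copy of
$\mathbb{Z}$:

\begin{theo}\label{nomodel}
Let $R$ be $H^\infty(D)$, $A(D)$ or $\mathcal{O}(\overline{D})$. Then
every infinite Diophantine subset of $R^k$ is uncountable.
\end{theo}

We therefore work with approximate integers, as Richardson
\cite{richardson} did for real elementary functions. He had the sine
function at his disposal, whereas here periodicity has to be produced by
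polynomial equations. It will come from the period map of the Legendre
family of elliptic curves. Omitting two values is a Diophantine
condition, and a function which omits two values lifts through the
modular function to a half-plane. Near the cusp, one algebraic inequality
between two such functions forces both lifts to be almost extremal for
Harnack's inequality. They are then known up to an exponentially small
error. Asking that the two functions agree at a further point confines a
logarithmic derivative to small neighbourhoods of the multiples of $5\pi$.

The closest earlier use of omitted values that we know of is by Blondel
and Gevers \cite{bg}. They used a transcendental extremal constant to
show that simultaneous stabilizability of three linear systems cannot be
tested by finitely many rational operations and sign conditions. Our
construction gives undecidability, in the sense of Turing, for an
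interpolation problem with omitted values:

\begin{coro}\label{corointer}
Consider finite systems of polynomial equations over $\mathbb{Q}$ in the
values and first derivatives of unknown functions $h_1,\ldots,h_N$, each
equation involving only one of the five points
$0,\,\frac13,\,-\frac12,\,\pm\frac i2$. No algorithm decides whether such
a system is satisfied by holomorphic maps
$h_j:D\rightarrow\mathbb{C}\setminus\{0,1\}$.
\end{coro}

The method needs both the hyperbolicity of $D$ and the absence of poles.
It says nothing about entire functions, nor about the fraction fields of
our rings.

Section \ref{1} contains the analytic part of the argument. Section
\ref{2} translates it into equations and proves theorem \ref{main}.
Theorem \ref{nomodel}, corollary \ref{corointer} and an extension to
several variables are proved in section \ref{3}.

\section{\label{1}A rigidity theorem for functions omitting two values}

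We start from two classical facts on the modular function $\lambda$
(see \cite[Chapter VII]{chandra}). It is a covering map from the upper
half-plane onto $\mathbb{C}\setminus\{0,1\}$. It also has an expansion
$\lambda(\tau)=16q-128q^2+\cdots$ in $q=e^{i\pi\tau}$, with integer
coefficients, which converges for $|q|<1$. Set
$$\Pi=\{s\in\mathbb{C},\ \re s>0\},\qquad
\Omega=\mathbb{C}\setminus\{0,16\},\qquad
\Lambda(s)=\frac{16}{\lambda(is/\pi)}.$$
Then $\Lambda:\Pi\rightarrow\Omega$ is a covering map. It has period
$2\pi i$ and is real on the real axis. Moreover
$\Lambda(s)=e^s\varphi(e^{-s})$, where $\varphi$ is holomorphic and
nowhere zero on $D$, with $\varphi(0)=1$. Hence, for $\re s\geq1$,
\begin{equation}\label{asym}
\Lambda(s)=e^s\bigl(1+O(e^{-\re s})\bigr),\qquad
\frac{\Lambda'(s)}{\Lambda(s)}=1+O(e^{-\re s}).
\end{equation}
The map $q\mapsto q/\varphi(q)$ is a local isomorphism at $0$. So every
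complex number $y$ of large modulus can be written as $y=\Lambda(s)$,
with $\re s=\log|y|+O(1)$.

For holomorphic maps $f,g:D\rightarrow\Omega$ and a constant $M>0$, we
introduce the conditions
\begin{equation}\label{conda}
f(0)=g(0),\qquad f(i/2)=g(i/2),\qquad f(-i/2)=g(-i/2),
\end{equation}
\begin{equation}\label{condb}
|f(1/3)-g(1/3)^4|\leq M\,|g(1/3)|^3,
\end{equation}
and the number
$$u(f,g)=\frac{f'(0)-g'(0)}{f(0)}.$$

\begin{theo}\label{rigid}
i) Given $M>0$ and $n_0\geq1$, there is an integer $T>0$ with the
following property. If $f,g:D\rightarrow\Omega$ are holomorphic, satisfy
(\ref{conda}) and (\ref{condb}), and $|f(0)|\geq T$, then
$$|u(f,g)-5\pi n|\leq e^{-n/2}$$
for some integer $n\geq n_0$.

ii) There are an integer $M_0>0$ and, for all large $n$, polynomials
$f_n,g_n\in\mathbb{Q}[z]$ which send $\overline{D}$ into $\Omega$, satisfy
(\ref{conda}) and (\ref{condb}) with $M=M_0$, and are such that
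$$|f_n(0)|\rightarrow\infty,\qquad u(f_n,g_n)-5\pi n\rightarrow0
\qquad(n\rightarrow\infty).$$
\end{theo}

Recall Harnack's inequality: if $F:D\rightarrow\Pi$ is holomorphic and
$\re F(0)=t$, then
\begin{equation}\label{harnack}
t\,\frac{1-|z|}{1+|z|}\leq\re F(z)\leq t\,\frac{1+|z|}{1-|z|}.
\end{equation}
In particular $t/2\leq\re F(1/3)\leq2t$. Put $w(z)=\frac{1+z}{1-z}$. The
upper bound is attained by $tw(z)$ and the lower one by $tw(-z)$. We need
to know that a function which comes close to one of the bounds is close
to the corresponding extremal.

\begin{lemm}\label{stab}
Let $F:D\rightarrow\Pi$ be holomorphic, with $F(0)=t+i\theta$ and
$t,\theta$ real. Take either $\eta=1$ and $\delta=2t-\re F(1/3)$, or
$\eta=-1$ and $\delta=\re F(1/3)-t/2$. Then
$$|F(z)-i\theta-t\,w(\eta z)|\leq16\sqrt{t\delta}
\qquad\text{for }|z|\leq1/2.$$
\end{lemm}
{\bf Proof.} By the Herglotz representation theorem
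\cite[Chapter 1]{duren}, there is a positive measure $\mu$ of mass $t$ on
the unit circle such that
$$F(z)=i\theta+\int\frac{\zeta+z}{\zeta-z}\,d\mu(\zeta).$$
Let $x=\re\zeta$. At $z=1/3$ the kernel has real part $4/(5-3x)$, and
$$2-\frac{4}{5-3x}=\frac{6(1-x)}{5-3x}\geq\frac38\,|\zeta-1|^2,\qquad
\frac{4}{5-3x}-\frac12=\frac{3(1+x)}{2(5-3x)}\geq\frac3{32}\,|\zeta+1|^2.$$
In both cases we get $\int|\zeta-\eta|^2d\mu\leq16\,\delta$. The
Cauchy--Schwarz inequality then gives
$\int|\zeta-\eta|\,d\mu\leq4\sqrt{t\delta}$. For $|z|\leq1/2$ we have
$$\left|\frac{\zeta+z}{\zeta-z}-w(\eta z)\right|
=\frac{2|z|\,|\zeta-\eta|}{|\zeta-z|\,|\eta-z|}\leq4\,|\zeta-\eta|,$$
and it remains to integrate this against $\mu$. \cqfd

{\bf Proof of theorem \ref{rigid}.} i) In this part the implied constants
depend only on $M$, and $T$ is taken large. Write
$$f(0)=g(0)=\Lambda(s_0),\qquad s_0=t+i\theta,\qquad t=\log|f(0)|+O(1).$$
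As $D$ is simply connected, there are holomorphic lifts
$F,G:D\rightarrow\Pi$ with
$$f=\Lambda\circ F,\qquad g=\Lambda\circ G,\qquad F(0)=G(0)=s_0.$$

By (\ref{harnack}), both $\re F(1/3)$ and $\re G(1/3)$ are at least
$t/2$. So (\ref{asym}) applies at these two points, and
$1/g(1/3)=O(e^{-t/2})$. Condition (\ref{condb}) now gives
$$\frac{f(1/3)}{g(1/3)^4}=1+O(e^{-t/2}).$$
Taking the logarithm of the modulus and using (\ref{asym}) again, we find
that $4\,\re G(1/3)-\re F(1/3)=O(e^{-t/2})$. In other terms,
$$\bigl(2t-\re F(1/3)\bigr)+4\bigl(\re G(1/3)-t/2\bigr)=O(e^{-t/2}).$$
Both brackets are nonnegative, so each of them is $O(e^{-t/2})$.

We apply lemma \ref{stab} to $F$ with $\eta=1$ and to $G$ with $\eta=-1$.
We have $\sqrt t\,e^{-t/4}=O(e^{-t/5})$ and
$w(z)-w(-z)=4z/(1-z^2)$. Hence
\begin{equation}\label{diff}
F(z)-G(z)=\frac{4tz}{1-z^2}+O(e^{-t/5})\qquad\text{for }|z|\leq1/2.
\end{equation}
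Cauchy's estimate gives $F'(0)-G'(0)=4t+O(e^{-t/5})$. By the second
formula in (\ref{asym}),
\begin{equation}\label{uval}
u(f,g)=\frac{\Lambda'(s_0)}{\Lambda(s_0)}\bigl(F'(0)-G'(0)\bigr)
=4t+O(e^{-t/5}).
\end{equation}

We now use the point $i/2$. There, $\re F$ and $\re G$ are at least $t/3$
by (\ref{harnack}). The equality $f(i/2)=g(i/2)$ and (\ref{asym}) thus
imply
$$e^{F(i/2)-G(i/2)}=1+O(e^{-t/3}).$$
By (\ref{diff}), the exponent is $8it/5+O(e^{-t/5})$. So there is an
integer $n$ such that $8t/5=2\pi n+O(e^{-t/5})$, that is,
$$4t=5\pi n+O(e^{-t/5}).$$
Together with (\ref{uval}), this yields
$u(f,g)=5\pi n+O(e^{-\pi n/4})$. Since $\pi/4>1/2$, and since $n$ is as
large as we wish once $T$ is large, i) follows.

\vspace{0.5cm}

ii) We use the extremal functions of a slightly larger disc. Let $n$ be
large, and set
$$r=1-e^{-10n},\qquad
t=\frac{\pi n(4+r^2)}{4r}=\frac{5\pi n}{4}+O(ne^{-10n}),$$
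$$\tilde f(z)=\Lambda\bigl(t\,w(rz)\bigr),\qquad
\tilde g(z)=\tilde f(-z).$$
These functions are holomorphic for $|z|<1/r$, take their values in
$\Omega$, and have real Taylor coefficients. By the choice of $t$,
$$t\,w(ir/2)-t\,w(-ir/2)=\frac{8irt}{4+r^2}=2\pi in.$$
Since $\Lambda$ has period $2\pi i$, the pair $(\tilde f,\tilde g)$
satisfies (\ref{conda}).

Next, $t\leq4n$, so that $t(1-r)=O(e^{-2t})$. Therefore
$$t\,w(r/3)=2t+O(e^{-2t}),\qquad t\,w(-r/3)=t/2+O(e^{-2t}),$$
and (\ref{asym}) gives
$$\tilde f(1/3)=e^{2t}\bigl(1+O(e^{-2t})\bigr),\qquad
\tilde g(1/3)=e^{t/2}\bigl(1+O(e^{-t/2})\bigr).$$
It follows that $\tilde f(1/3)-\tilde g(1/3)^4=O(e^{3t/2})$. So
(\ref{condb}) holds, with strict inequality, for an integer $M=M_0$
independent of $n$. We also have
$\tilde f(0)=\Lambda(t)\rightarrow\infty$ and
$$u(\tilde f,\tilde g)=4tr\,\frac{\Lambda'(t)}{\Lambda(t)}=5\pi n+o(1).$$

It remains to pass to polynomials. By (\ref{conda}), we may write
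$\tilde f-\tilde g=z(4z^2+1)\tilde k$, where $\tilde k$ is holomorphic
for $|z|<1/r$ and has real Taylor coefficients. Approximate $\tilde g$ and
$\tilde k$ uniformly on $\overline{D}$ by $g_n,k_n\in\mathbb{Q}[z]$, and put
$$f_n=g_n+z(4z^2+1)k_n.$$
Then (\ref{conda}) holds exactly, and $u(f_n,g_n)=k_n(0)/f_n(0)$. The
other requirements are met as soon as the approximation is close enough.
\cqfd

\section{\label{2}Proof of theorem \ref{main}}

Since $R_0\subset\mathcal{O}(D)$, ii) implies iii) for any system. We
have to construct $\Sigma_P$ so that i) implies ii) and iii) implies i).
Both rings contain $\mathbb{Q}$. We may thus use coefficients in
$\mathbb{Q}[z]$ and clear denominators at the end.

The system is assembled from three kinds of blocks. Each occurrence of a
block has its own auxiliary unknowns. We say that a block holds in a ring
if these unknowns can be given values in that ring which solve it.

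The first block, with auxiliary unknown $y$, is
$$\mathrm{O}(f):\qquad f(f-16)\,y=1.$$
It holds in $\mathcal{O}(D)$ exactly when $f(D)\subset\Omega$. It holds in
$R_0$ if $f\in R_0$ and $f(\overline{D})\subset\Omega$.

The second block bounds the value of a function at a point
$p\in\{0,1/3\}$. Its auxiliary unknowns are $b,c_1,c_2$:
$$\mathrm{B}_p(v):\qquad\mathrm{O}(b),\qquad b-8=(2z+1)\,c_1,\qquad
b-8-v=(z-p)\,c_2.$$

\begin{lemm}\label{bound}
There is an integer $K\geq1$ such that, for $p\in\{0,1/3\}$:

i) if $\mathrm{B}_p(v)$ holds in $\mathcal{O}(D)$, then $|v(p)|\leq K$;

ii) if $v\in R_0$ and $|v(p)|\leq1$, then $\mathrm{B}_p(v)$ holds in $R_0$.
\end{lemm}
{\bf Proof.} The block says that $b$ maps $D$ to $\Omega$, that
$b(-1/2)=8$, and that $b(p)=8+v(p)$. So i) is a case of Schottky's
theorem. Explicitly, fix $s_1\in\Pi$ with $\Lambda(s_1)=8$, and lift $b$
to a map $D\rightarrow\Pi$ sending $-1/2$ to $s_1$. By the Schwarz--Pick
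lemma, the lift sends $p$ into a compact subset of $\Pi$ which does not
depend on $b$, and $\Lambda$ is bounded on this subset.

For ii), note that $v(p)\in\mathbb{Q}$, and take
$$b=8+v(p)\,\frac{2z+1}{2p+1}.$$
Then $|b-8|\leq3$ on $\overline{D}$, so $\mathrm{O}(b)$ holds in $R_0$.
The quotients $c_1$ and $c_2$ also lie in $R_0$. \cqfd

Put $\alpha=5\pi$, and fix $\alpha'\in\mathbb{Q}$ with
$|\alpha-\alpha'|\leq1/(2K)$. Addition, successor and squaring will be
tested by the polynomials
$$E_1=x_1+x_2-x_3,\qquad E_2=x_2-x_1-\alpha',\qquad
E_3=x_1^2-(x_2-x_1)\,x_3.$$

\begin{lemm}\label{tests}
There is an integer $n_0\geq1$ with the following property. Let
$m_1,m_2,m_3\geq n_0$ be integers, and let $x_j\in\mathbb{C}$ satisfy
$|x_j-\alpha m_j|\leq e^{-m_j/2}$. Then:

i) $|E_1|\leq1/K$ if $m_3=m_1+m_2$, and $|E_1|>1$ otherwise;

ii) $|E_2|\leq1/K$ if $m_2=m_1+1$, and $|E_2|>1$ otherwise;

iii) assuming $m_2=m_1+1$, we have $|E_3|\leq1/K$ if $m_3=m_1^2$, and
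$|E_3|>1$ otherwise.
\end{lemm}
{\bf Proof.} Let $o(1)$ stand for quantities which tend to $0$ as
$n_0\rightarrow\infty$, uniformly in the $m_j$ and $x_j$. We have
$$E_1=\alpha(m_1+m_2-m_3)+o(1),\qquad
E_2=\alpha(m_2-m_1-1)+(\alpha-\alpha')+o(1).$$
If $m_2=m_1+1$, then $x_2-x_1=\alpha+O(e^{-m_1/2})$, so that
$$\frac{x_1^2}{x_2-x_1}=\alpha m_1^2+O(m_1^2e^{-m_1/2})=\alpha m_1^2+o(1).$$
In this case
$E_3=(\alpha+o(1))\bigl(\alpha(m_1^2-m_3)+o(1)\bigr)$.
As $\alpha>15$, the three statements follow. \cqfd

We fix this $n_0$. Let $M_0$ be given by theorem \ref{rigid} ii), and let
$T$ be given by theorem \ref{rigid} i) for $M=KM_0$ and $n_0$. The numbers
$K,\alpha',M_0,T$ are rational and are chosen once and for all,
independently of $P$. The third block, with auxiliary unknowns $f,g,a,c$, is
$$\mathrm{U}(v):\qquad\left\{
\begin{array}{ll}
\mathrm{O}(f),\quad\mathrm{O}(g),&\quad f-g=z(4z^2+1)\,f\,v,\\[1mm]
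f-g^4=M_0\,g^3a,&\quad\mathrm{B}_{1/3}(a),\\[1mm]
f\,c=KT,&\quad\mathrm{B}_0(c).
\end{array}\right.$$

\begin{lemm}\label{integers}
i) If $\mathrm{U}(v)$ holds in $\mathcal{O}(D)$, there is a unique integer
$\nu(v)\geq n_0$ such that
$$|v(0)-\alpha\,\nu(v)|\leq e^{-\nu(v)/2}.$$

ii) There is an $n_1\geq n_0$ such that, for each $n\geq n_1$, the block
$\mathrm{U}(v_n)$ holds in $R_0$ for some $v_n\in R_0$ with $\nu(v_n)=n$.
\end{lemm}
{\bf Proof.} i) The first line shows that $f$ and $g$ map $D$ to $\Omega$,
that they satisfy (\ref{conda}), and that $v(0)=u(f,g)$. By lemma
\ref{bound} i), the second line gives (\ref{condb}) with $M=KM_0$, and
the third gives $|f(0)|\geq T$. So theorem \ref{rigid} i) applies.
Uniqueness holds because $\alpha>2$.

ii) Take $f=f_n$ and $g=g_n$ as in theorem \ref{rigid} ii). They are units
of $R_0$, and $\mathrm{O}(f)$, $\mathrm{O}(g)$ hold in $R_0$. By
(\ref{conda}), $z(4z^2+1)$ divides $f-g$ in $\mathbb{Q}[z]$. The three
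equations of the block therefore define elements $v=v_n$, $a$ and $c$ of
$R_0$. We have $|a(1/3)|\leq1$ by (\ref{condb}), and $|c(0)|\leq1$ for $n$
large. By lemma \ref{bound} ii), $\mathrm{U}(v_n)$ holds in $R_0$.
Finally $v_n(0)-\alpha n\rightarrow0$, so $\nu(v_n)=n$ for $n$ large.
\cqfd

Only large integers are represented in this way, so we first rewrite the
equation $P=0$ in a form where large integers suffice. Substitute
$X_i=Y_i-Z_i$, and write
$$P(Y-Z)=P_+(Y,Z)-P_-(Y,Z),$$
where $P_+$ and $P_-$ have nonnegative integer coefficients. Adding
$Y_1+1$ to both, we may suppose that both are nonconstant and have a
positive constant term.

We compute $P_+$ and $P_-$ step by step, with one new unknown for each
intermediate result, and with the same unknown for the two final results.
A product $x''=xx'$ is expressed by
$$(x+x')^2=x^2+x'^2+x''+x'',$$
and the constant terms are added one unit at a time. This produces a
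finite system $S_P$ of equations of the three types
\begin{equation}\label{types}
x''=x+x',\qquad x'=x+1,\qquad x''=x^2.
\end{equation}
Along with each equation $x''=x^2$, we also put in $S_P$ an equation
$x'=x+1$, with a new unknown $x'$.

An integer solution of $S_P$ gives a zero of $P$. Conversely, suppose that
$P$ has a zero. Adding one large integer to all the $Y_i$ and $Z_i$, we
can represent this zero with $Y_i,Z_i\geq n_1$. Every other unknown is
obtained from these by sums, products and successors. So $S_P$ has a
solution in which all the unknowns are at least $n_1$.

We now define $\Sigma_P$. For each unknown $x$ of $S_P$, it has an unknown
$v_x$ and the block $\mathrm{U}(v_x)$. For each equation of $S_P$ it has,
according to the type in (\ref{types}), the block
$$\mathrm{B}_0\bigl(KE_1(v_x,v_{x'},v_{x''})\bigr),\qquad
\mathrm{B}_0\bigl(KE_2(v_x,v_{x'})\bigr),\qquad
\mathrm{B}_0\bigl(KE_3(v_x,v_{x'},v_{x''})\bigr).$$
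In the last case, $x'$ is the successor of $x$ introduced above. The
system $\Sigma_P$ is computable from $P$.

Suppose that $\Sigma_P$ has a solution in $\mathcal{O}(D)$. Lemma
\ref{integers} i) provides integers $\nu(v_x)\geq n_0$. By lemma
\ref{bound} i), each of the expressions $E_j$ occurring in $\Sigma_P$ has
modulus at most $1$ at $z=0$. By lemma \ref{tests}, the integers
$\nu(v_x)$ satisfy the equations of the first two types, and then also
those of the third. So they solve $S_P$, and $P$ has a zero.

Suppose conversely that $P$ has a zero. Choose a solution of $S_P$ in
integers at least $n_1$, and set $v_x=v_n$ when $x$ has the value $n$. The
blocks $\mathrm{U}(v_x)$ hold in $R_0$ by lemma \ref{integers} ii). By
lemma \ref{tests}, each expression $KE_j$ occurring in $\Sigma_P$ is an
element of $R_0$ of modulus at most $1$ at $z=0$. The remaining blocks thus
hold in $R_0$ by lemma \ref{bound} ii). \cqfd

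\section{\label{3}Diophantine sets of bounded functions and other
applications}

The systems $\Sigma_P$ can be used over any ring which sits between $R_0$
and $\mathcal{O}(D)$ in the following weak sense:

\begin{coro}\label{corogen}
Let $R$ be a commutative $\mathbb{Z}[z]$-algebra admitting morphisms of
$\mathbb{Z}[z]$-algebras $R_0\rightarrow R\rightarrow\mathcal{O}(D)$. Then
Hilbert's tenth problem for $R$ is undecidable.
\end{coro}
{\bf Proof.} The two morphisms carry solutions to solutions. By theorem
\ref{main}, $\Sigma_P$ is then solvable in $R$ if and only if $P$ has an
integer zero. \cqfd

Besides the rings of corollary \ref{coroh10}, this covers the Wiener
algebra of absolutely convergent Taylor series, the ring of functions
holomorphic on $D$ and smooth up to the boundary, and the ring of
algebraic functions holomorphic near $\overline{D}$. It covers the subrings
of all these defined by having real Taylor coefficients. It also applies to
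the bounded holomorphic functions on the unit ball or polydisc of
$\mathbb{C}^d$, and to those continuous up to the boundary. There $z$ is
the first coordinate, and the second morphism is restriction to the first
axis.

\vspace{0.5cm}

{\bf Proof of corollary \ref{corointer}.} Among the unknowns of
$\Sigma_P$, keep the functions $f,g,b$ which are subject to a block
$\mathrm{O}$. These blocks say that they map $D$ to $\Omega$. We eliminate
the other unknowns as follows.

In $\mathrm{U}(v)$, the function $v$ exists exactly when (\ref{conda})
holds, while $a$ and $c$ always exist. The values $v(0)$ and $c(0)$ are
rational expressions in the values and derivatives of $f,g$ at $0$, with
denominator $f(0)$. The value $a(1/3)$ is a rational expression in the
values of $f,g$ at $1/3$, with denominator $g(1/3)^3$. The last two
equations of a block $\mathrm{B}_p$ prescribe $b(-1/2)$, and express $b(p)$
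as a polynomial over $\mathbb{Q}$ in the values just listed at the point $p$.

The denominators do not vanish, so we may clear them. Dividing all the
functions by $16$, we obtain a system of the required form. It is solvable
exactly when $\Sigma_P$ is solvable in $\mathcal{O}(D)$. \cqfd

We end with theorem \ref{nomodel}. The argument is Newton's method in the
form given by Tougeron \cite{tougeron}. Fehm \cite{fehm} has results in
the same spirit for Diophantine subsets of ample fields.

\vspace{0.5cm}

{\bf Proof of theorem \ref{nomodel}.} The ring $R$ is an integral domain;
let $L$ be its fraction field. Let $V\subset L^N$ be the zero set of a
system with coefficients in $R$. Suppose that some coordinate, say $x_1$,
takes infinitely many values on $V\cap R^N$. It suffices to show that it
takes uncountably many.

Among the Zariski closed subsets $W\subset V$ such that $x_1$ takes
infinitely many values on $W\cap R^N$, choose a minimal one. Then $W$ is
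irreducible, and $W\cap R^N$ is Zariski dense in it. Let
$I\subset L[x_1,\ldots,x_N]$ be its ideal and $c$ its codimension. The
function $x_1$ on $W$ is transcendental over $L$, and $L$ has
characteristic $0$. So there is a smooth point $s\in W\cap R^N$ such that
$dx_1$ does not vanish on the tangent space $T_sW$.

By smoothness, there are polynomials $h_1,\ldots,h_c\in I$ and $q$, all
with coefficients in $R$, such that
$$q(s)\neq0,\qquad qI\subset(h_1,\ldots,h_c)\,L[x_1,\ldots,x_N],$$
and such that the Jacobian matrix $J$ of $h=(h_1,\ldots,h_c)$ at $s$ has
rank $c$. Clearing denominators, we find an $N\times c$ matrix $Q$ over
$R$, a nonzero $\delta\in R$ and a vector $\xi\in R^N$ with
$$JQ=\delta\,\mathrm{Id},\qquad J\xi=0,\qquad\xi_1\neq0.$$
Taylor's formula reads
$$h(s+\delta\eta)=\delta J\eta+\delta^2H(\eta),$$
where the polynomial map $H$ has coefficients in $R$ and no term of degree
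less than $2$. For $\eta=\epsilon\xi+Qy$, with $\epsilon\in\mathbb{C}$ and
$y\in R^c$, this becomes
$$h(s+\delta\eta)=\delta^2\bigl(y+H(\epsilon\xi+Qy)\bigr).$$

The finitely many elements of $R$ used so far lie in a Banach algebra
$B\subset R$. For $H^\infty(D)$ and $A(D)$ we take $B=R$. For
$\mathcal{O}(\overline{D})$ we take the disc algebra of a slightly larger
disc. By the implicit function theorem in $B^c$, the equation
$y+H(\epsilon\xi+Qy)=0$ has, for small $\epsilon$, a solution
$y(\epsilon)=O(\epsilon^2)$ depending continuously on $\epsilon$. We get
points
$$s_\epsilon=s+\epsilon\,\delta\xi+O(\epsilon^2)\in B^N,\qquad
h(s_\epsilon)=0.$$
For small $\epsilon$ we have $q(s_\epsilon)\neq0$. So $I$ vanishes at
$s_\epsilon$, and $s_\epsilon\in V\cap R^N$. Since $\delta\xi_1\neq0$, the
continuous map $\epsilon\mapsto x_1(s_\epsilon)$ is not constant on a small
disc. Its image is then a connected subset of $B$ with more than one
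point, hence is uncountable. \cqfd

\end{document}
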